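\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,enumerate}

\title{Rotation planes of pseudoholomorphic curves in the four-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\el}{\mathcal{L}}
\newcommand{\hh}{\mathcal{H}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\begin{document}

\begin{abstract}
We determine the rotation set of entire pseudoholomorphic curves in a
four-torus, for any almost complex structure tamed by a constant symplectic
form. It is a two-sphere in the Grassmannian $S^2\times S^2$ of oriented
planes, namely the graph of a $1$-Lipschitz map. Every such graph on which the
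symplectic form is positive is a limit of rotation sets. The sphere gives the
homogenized Cauchy--Riemann equation, and it coincides with the set of rays of
square zero in the closure of the tame cone. No smallness or Diophantine
condition is assumed.
\end{abstract}
\maketitle

\section{Introduction}

Let $X=\rr^4/\Gamma$ be a torus and $J$ a smooth almost complex structure on
$X$, tamed by a constant symplectic form $\omega$. After a linear change of
coordinates and a scaling of $\omega$, we may suppose that
$\omega=dx_1\wedge dx_2+dx_3\wedge dx_4$ and that $X$ has volume $1$.
If $J$ is constant, the affine complex lines give entire curves $\cc\to X$
whose directions form a two-sphere. Our subject is what becomes of this
sphere when $J$ is arbitrary.

J. Moser \cite{mo} began the study of this question with a persistence theorem
of KAM type. It applies to small perturbations of a constant structure and to
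Diophantine directions. For rational directions, S. Kuksin \cite{ku} showed
that closed pseudoholomorphic tori of a given homotopy type exist for one open
set of structures and are absent for another. The basic non-perturbative result
is due to V. Bangert \cite{ba}: there is always a nonconstant entire curve.
M. Gromov \cite{g2} proposed to develop a theory of these curves. Bangert's
theorem has recently been extended to other manifolds by S. Cattalani
\cite{c1}, U. Fuchs and Y. Yang \cite{fy}, and A. Nguyen \cite{ng}.
These existence theorems do not tell in which directions the curves go. In the
language of Aubry--Mather theory, they leave the rotation set undetermined.
We determine it here.

\medskip

We need some notation. We identify $H_2(X,\rr)$ with $\Lambda^2\rr^4$, and write
$\alpha\cdot\alpha'$ for the intersection form. In terms of self-dual and
anti-self-dual parts,
$\alpha\cdot\alpha'=\langle\alpha^+,\alpha'^+\rangle-\langle\alpha^-,\alpha'^-\rangle$.
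An oriented plane is a ray of $2$-vectors of square zero. We represent it by
$P=a+b$, where $a$ and $b$ belong to the unit spheres $S^-\subset\Lambda^-$ and
$S^+\subset\Lambda^+$. Then
\begin{equation}\label{eq_lip}
(a+b)\cdot(a'+b')=\tfrac12\left(\abs{a-a'}^2-\abs{b-b'}^2\right).
\end{equation}
The form $\omega$ is positive on $P$ exactly when $b$ lies in an open hemisphere
$S^+_\omega$.

As in J. Mather's theory \cite{ma}, rotation vectors are attached to invariant
measures. Let $\mathcal{M}$ be the space of $J$-holomorphic maps $\cc\to X$, with
the $C^\infty_{loc}$ topology, and write $z=s+it$. A {\em stationary curve} is a
probability measure $m$ on $\mathcal{M}$ which is invariant under the
translations of $\cc$ and has finite energy $e(m)=\int\abs{du(0)}^2dm(u)$. Its
{\em class} is
$$[m]=\int u_s(0)\wedge u_t(0)\,dm(u)\in\Lambda^2\rr^4 .$$

\begin{theo}\label{theo_sphere}
Let $J$ be tamed by $\omega$. There is a $1$-Lipschitz map
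$\beta_J:S^-\to S^+_\omega$ such that, for an oriented plane $P=a+b$, the
following are equivalent.
\begin{enumerate}[\em i.]
\item $b=\beta_J(a)$.
\item $P$ is the class of a stationary curve.
\item $P$ is the class of a closed positive current.
\item The Poincar\'e dual of $P$ is a limit of classes of symplectic forms taming $J$.
\end{enumerate}
\end{theo}

We call the graph $\Lambda_J$ of $\beta_J$ the {\em rotation sphere}. For the
standard structure $\beta_J$ is constant. Thus every standard complex direction
survives the passage to $J$ after a unique tilt, whatever its arithmetic
nature.

Our second result concerns individual curves. An entire curve is {\em
asymptotically linear} if its lift to $\rr^4$ satisfies $u(z)=Az+o(\abs z)$ for
some real linear map $A\neq0$. A plane of $\Lambda_J$ is {\em extremal} if it
spans an extremal ray of the convex cone generated by $\Lambda_J$. By
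(\ref{eq_lip}), the plane $a+\beta_J(a)$ is extremal whenever
$\abs{\beta_J(a')-\beta_J(a)}<\abs{a'-a}$ for all $a'\neq a$. Two curves {\em
cross} if the equation $u(z)=u'(w)$ has an isolated solution.

\begin{theo}\label{theo_curves}
Let $J$ be tamed by $\omega$.
\begin{enumerate}[\em i.]
\item Let $r_n\to\infty$, and let $u_n:\dd\to\rr^4$ be $J$-holomorphic disks of
area $O(r_n^2)$. A subsequence of $(u_n-u_n(0))/r_n$ converges locally uniformly
to a map $V\in W^{1,2}$. At almost every point, either $dV=0$, or $dV$ has rank
two and its oriented image belongs to $\Lambda_J$.
\item The asymptotic plane $A(\cc)$ of an asymptotically linear curve belongs to
$\Lambda_J$. Every extremal plane of $\Lambda_J$ is such an asymptotic plane, and
every plane of $\Lambda_J$ is a positive average of them.
\item Two asymptotically linear curves in $\rr^4$ with transverse asymptotic
planes meet exactly once. If $m$, $m'$ are stationary curves with
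$[m]\cdot[m']=0$, for instance with the same class $P\in\Lambda_J$, then
$m\otimes m'$-almost every pair of curves does not cross in $X$.
\end{enumerate}
\end{theo}

Item i is a homogenization theorem: at large scale, $J$-holomorphic disks solve
a translation invariant, generally nonlinear, first order system. Smooth graphs
of strict contractions $S^-\to S^+$ are the elliptic systems of Gromov \cite{g1}
and B. McKay \cite{mc}. The last theorem shows that the homogenized system can
degenerate, and that it obeys no further closed constraint.

\begin{theo}\label{theo_dense}
On the space of smooth structures tamed by $\omega$, the map $J\mapsto\beta_J$ is
continuous for the uniform topologies. Its image is dense in the space of all
$1$-Lipschitz maps $S^-\to S^+_\omega$. Moreover, there are $X$ and $J$ for which,
in suitable orthonormal coordinates,
$$\beta_J(t_1,t_2,t_3)=(\abs{t_1},\abs{t_2},\abs{t_3}).$$
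\end{theo}

In particular the Lipschitz constant $1$ is sharp, and $\Lambda_J$ need not be
$C^1$. We do not decide which graphs are realized exactly, nor whether a
non-extremal plane is always the asymptotic plane of a single curve.

\medskip

We never construct a curve with a prescribed direction. We study the convex cone
$\el$ of all classes $[m]$ and bound it from both sides. It is not too large,
because stationary curves intersect every closed positive current
nonnegatively. It is not too small, because Gromov's disks with Lagrangian
boundary show that no degenerate $2$-form is positive on it. Convex duality
then forces the null rays of $\el$ to form a complete graph, much as in the
theory of maximal monotone operators.

Section \ref{sec_prelim} collects standard facts. Stationary curves and
homogenization are treated in \S\ref{sec_stat}, and positivity of intersections
in \S\ref{sec_isect}. We prove Theorems \ref{theo_sphere} and \ref{theo_curves}
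in \S\ref{sec_sphere}, and Theorem \ref{theo_dense} in \S\ref{sec_vary}.

\section{Curves and currents}\label{sec_prelim}

We use the same letter for a map from a disk or from $\cc$ to $X$ and for a lift
to $\rr^4$. Constants denoted by $c$ or $C$ are positive and may vary. Let
$D_r\subset\cc$ be the disk of radius $r$ about $0$.

\subsection{Estimates}
Since $\omega$ tames $J$, there is a constant $K$ such that every $J$-holomorphic
map satisfies
\begin{equation}\label{eq_qr}
\abs{du}^2\leq K\,\omega(u_s,u_t).
\end{equation}
Multiply by the square of a cut-off function and integrate by parts. This
gives, for every $x\in\rr^4$,
\begin{equation}\label{eq_cacc}
\int_{D_r}\abs{du}^2\leq Cr^{-2}\int_{D_{2r}}\abs{u-x}^2 .
\end{equation}
By the Sobolev--Poincar\'e inequality and Gehring's lemma
\cite[Chapter V]{gi}, there are $p>2$ and $C$, depending only on $K$, such that
\begin{equation}\label{eq_gehring}
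r^{-2}\int_{D_r}\abs{du}^p\leq C\Big(r^{-2}\int_{D_{2r}}\abs{du}^2\Big)^{p/2}.
\end{equation}
We fix this $p$. The estimates hold for disks with any center.

We use two consequences of a local $L^p$ bound on derivatives. First, a family
of $J$-holomorphic maps to $X$ with such a bound is relatively compact in
$C^\infty_{loc}$ \cite[Appendix B]{ms}. Second, if maps $V_n$ to $\rr^4$ converge
weakly to $V$ in $W^{1,p}_{loc}$, then they converge locally uniformly, and
$(V_n)_s\wedge(V_n)_t\to V_s\wedge V_t$ weakly in $L^{p/2}_{loc}$. This is the
classical weak continuity of minors.

\subsection{Local structure}\label{subs_local}
The following facts are standard consequences of the local theory of
$J$-holomorphic curves; see \cite{mw} and \cite[Chapter 2 and Appendix E]{ms}.
\begin{itemize}
\item[-] At an isolated zero, the map $(z,w)\mapsto u(z)-u'(w)$ has positive
local degree.
\item[-] A proper $J$-holomorphic map $\cc\to\rr^4$ is a finite branched cover
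followed by a map which is injective off a discrete set. The images of two such
maps coincide or have discrete intersection.
\item[-] A simple closed connected $J$-holomorphic curve $Y$ of genus $g$ in $X$
satisfies $[Y]\cdot[Y]\geq 2g-2$, with equality only if it is embedded. This is
the adjunction inequality, with $c_1(X,J)=0$. Also $g\geq1$, since $\pi_2(X)=0$.
\end{itemize}

\subsection{Positive currents}
Consider the bundle of pairs $(x,\xi)$, where $x\in X$ and $\xi$ is the positively
oriented unit $2$-vector of a $J_x$-complex line. A {\em positive current} is
given by a finite positive measure $\mu$ on this bundle, through
$T(\varphi)=\int\varphi_x(\xi)\,d\mu(x,\xi)$. We denote by $\norm T$ the
projection of $\mu$ to $X$. If $T$ is closed, its class is $[T]=\int\xi\,d\mu$.
The mass of $\mu$ is comparable to $\omega([T])$.

We will use D. Sullivan's duality theorem \cite[Theorem I.7]{su}: a cohomology
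class which is positive on every nonzero closed positive current contains a
symplectic form taming $J$.

\section{Stationary curves}\label{sec_stat}

In this section we show that the set $\el$ of classes of stationary curves
contains the tangent planes of all large scale limits of disks. The arguments
are in the spirit of stochastic homogenization \cite[Chapter 7]{jko}. We write
$\ee$ for integration with respect to $m$.

Replacing $u(z)$ by $u(\tau z)$ multiplies $e(m)$ and $[m]$ by $\tau^2$. Hence
$\el$ is a convex cone. By (\ref{eq_qr}), $\omega([m])\geq e(m)/K$.

A stationary curve defines a positive current
$T_m(\varphi)=\ee\,[\varphi_{u(0)}(u_s(0),u_t(0))]$. This current is closed. Indeed,
let $\lambda$ be a $1$-form on $X$ and $\chi$ a test function on $\cc$ of
integral $1$. By invariance the $1$-form $\ee\,[u^*\lambda]$ has constant
coefficients, so
$$T_m(d\lambda)=\ee\int\chi\,u^*d\lambda=-\int d\chi\wedge\ee\,[u^*\lambda]=0 .$$
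Its class is $[m]$.

\begin{prop}\label{prop_ergodic}
Let $m$ be an ergodic stationary curve, and $A=\ee\,[du(0)]$. Then
$u(z)=Az+o(\abs z)$ almost surely, and
$$[m]=A(1)\wedge A(i),\qquad \ee\abs{du(0)}^p\leq C_0\,e(m)^{p/2},$$
where $C_0$ depends only on $K$. In particular $A$ is injective if $e(m)>0$.
\end{prop}

\begin{proof}
Let $r\to\infty$ in (\ref{eq_gehring}). The ergodic theorem gives the moment
bound. It also shows that for almost every $u$, the derivatives of
$V_r(z)=(u(rz)-u(0))/r$ converge weakly in $L^p_{loc}$ to the constant $A$, and
that $(V_r)_s\wedge(V_r)_t$ converges weakly to the constant $[m]$. Thus $V_r\to A$
locally uniformly, and weak continuity of minors identifies $[m]$.
\end{proof}

We will take limits of measures by means of the following remark. Let $m_n$ be
the laws of random $J$-holomorphic maps to $X$, defined on disks which exhaust
$\cc$. Assume that for some $M$ and every $k$,
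\begin{equation}\label{eq_tight}
\limsup_{n\to\infty}\ \sup_{\abs w\leq k}\int\abs{du(w)}^p\,dm_n\leq M .
\end{equation}
By Markov's inequality and the compactness recalled in \S\ref{sec_prelim}, the
laws of the restrictions to each disk are tight in the $C^\infty$ topology. So a
subsequence converges to a probability measure on $\mathcal M$, which satisfies
the same moment bound. Since $p>2$, the expectations of $\abs{du(0)}^2$ and of
$u_s(0)\wedge u_t(0)$ pass to the limit.

\begin{prop}\label{prop_closed}
The cone $\el$ is closed.
\end{prop}

\begin{proof}
Let $\mathcal K$ be the set of stationary curves with $e(m)=1$ and
$\ee\abs{du(0)}^p\leq C_0$. By the preceding remark their classes form a compact
set, on which $\omega\geq1/K$. It suffices to show that this set generates $\el$.

Let $m=\int m_y\,d\nu(y)$ be the ergodic decomposition of a stationary curve
with $e(m)>0$. When $e(m_y)>0$, rescale $m_y$ to an ergodic stationary curve
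$\tilde m_y$ of energy $1$. It belongs to $\mathcal K$ by Proposition
\ref{prop_ergodic}. So does $e(m)^{-1}\int e(m_y)\,\tilde m_y\,d\nu(y)$, whose class
is $[m]/e(m)$.
\end{proof}

\begin{prop}\label{prop_homog}
Let $r_n\to\infty$, and let $u_n:\dd\to\rr^4$ be $J$-holomorphic maps with
$\int_\dd\abs{du_n}^2=O(r_n^2)$. A subsequence of $V_n=(u_n-u_n(0))/r_n$ converges
weakly in $W^{1,2}(\dd)$ and locally uniformly. Its limit $V$ satisfies, almost
everywhere,
$$V_s\wedge V_t\in\el\quad\text{and}\quad\abs{dV}^2\leq K\,\omega(V_s,V_t).$$
\end{prop}

\begin{proof}
The $dV_n$ are bounded in $L^2(\dd)$, hence in $L^p_{loc}$ by (\ref{eq_gehring}).
Since $V_n(0)=0$, the Morrey and Poincar\'e inequalities give the convergent
subsequence. Inequality (\ref{eq_qr}) passes to the limit, by lower
semicontinuity on the left and weak continuity on the right.

Fix a disk $B\Subset\dd$. Let $m_n$ be the law of the map
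$$w\mapsto u_n(z+w/r_n)\in X,$$
where $z$ is uniformly distributed in $B$. The derivative of this map at $w$ is
$dV_n(z+w/r_n)$, so (\ref{eq_tight}) holds. Let $m$ be a limit of the $m_n$.
Translating $w$ by $w_0$ amounts to translating $B$ by $w_0/r_n$, so $m$ is
invariant. Its class is
$$[m]=\lim\frac1{\abs B}\int_B(V_n)_s\wedge(V_n)_t=\frac1{\abs B}\int_BV_s\wedge V_t .$$
Thus the mean of $V_s\wedge V_t$ over every disk $B\Subset\dd$ lies in $\el$. We
conclude by Lebesgue's differentiation theorem and Proposition
\ref{prop_closed}.
\end{proof}

\section{Geometric intersection}\label{sec_isect}

\subsection{Positivity}
The upper bound on $\el$ is the following statement. Positivity of intersections
between a closed curve and a closed positive current was studied by Cattalani
\cite{c2}.

\begin{prop}\label{prop_positive}
If $m$ is a stationary curve and $T$ a closed positive current, then
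$[T]\cdot[m]\geq0$.
\end{prop}

We will regularize by translations of size $\e$. They do not preserve $J$, but
the resulting loss of positivity is only of order $\e^2$. This is the content of
the first of three lemmas.

\begin{lem}\label{lem_angle}
Let $\xi$ and $\eta_0$ be the unit $2$-vectors of two $J_x$-complex lines, and let
$\eta$ be any unit $2$-vector of square zero. Then
$\xi\cdot\eta\geq-C\abs{\eta-\eta_0}^2$, with $C$ independent of $x$.
\end{lem}

\begin{proof}
If the two complex lines are spanned by unit vectors $v$ and $v'$, then
$\xi\cdot\eta_0$ is comparable to $\abs{\det_\cc(v,v')}^2$. Hence
$\xi\cdot\eta_0\geq c\abs{\xi-\eta_0}^2$. Put $\gamma=\xi-\eta_0$ and
$\delta=\eta_0-\eta$. Since $\xi$, $\eta_0$ and $\eta$ have square zero,
$$\xi\cdot\eta=-\tfrac12(\gamma+\delta)\cdot(\gamma+\delta)
=\xi\cdot\eta_0-\gamma\cdot\delta-\tfrac12\,\delta\cdot\delta
\geq c\abs\gamma^2-\abs\gamma\abs\delta-\tfrac12\abs\delta^2
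\geq-C\abs\delta^2.\qedhere$$
\end{proof}

The second lemma is the usual Lelong inequality.

\begin{lem}\label{lem_lelong}
If $T$ is a closed positive current, then $\norm T(B(x,r))\leq C_T\,r^2$ for all
$x$ and $r$.
\end{lem}

\begin{proof}
Choose affine coordinates centered at $x$ in which $J_x=i$. They distort the
metric by a bounded factor. In these coordinates let $M(r)$ be the mass of $T$ in
the ball of radius $r$. Write the standard K\"ahler form as $d\lambda$, with
$\abs{\lambda_y}=\abs y/2$. On a $J_y$-complex line, $d\lambda$ is at least
$1-C\abs y$ times the area form.

Apply $T(d(\chi\lambda))=0$ to radial cut-off functions $\chi$ approximating the
indicator of the ball. For almost every small $r$ we get
$(1-Cr)M(r)\leq\frac r2M'(r)$. Since $M$ is nondecreasing, so is
$e^{2Cr}M(r)/r^2$.
\end{proof}

A stationary curve $m$ is {\em diffuse} if $\norm{T_m}$ gives no mass to Borel
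sets of finite two-dimensional Hausdorff measure $\hh^2$.

\begin{lem}\label{lem_torus}
Let $m$ be an ergodic stationary curve which is not diffuse. Then almost every
$u$ takes its values in an embedded $J$-holomorphic torus, whose class is a
positive multiple of $[m]$.
\end{lem}

\begin{proof}
Let $E$ satisfy $\hh^2(E)<\infty$ and $\norm{T_m}(E)>0$. By the ergodic theorem,
for almost every $u$ and all large $R$,
\begin{equation}\label{eq_visit}
\int_{D_R}\mathbf 1_E(u)\abs{u_s\wedge u_t}\geq cR^2 .
\end{equation}
By Proposition \ref{prop_ergodic} the lift of $u$ is asymptotic to an injective
linear map $A$. So it is proper, of some finite degree $d$ onto its image
$\Sigma\subset\rr^4$.

Let $G=\{k\in\Gamma:\Sigma+k=\Sigma\}$. Since $\Sigma$ is asymptotic to the plane
$A(\cc)$, the group $G$ lies in this plane. For $k\in\Gamma\setminus G$ the set
$\Sigma\cap(\Sigma+k)$ is discrete. Hence, with countably many exceptions, the
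preimages in $\Sigma$ of a point of $X$ form at most one $G$-orbit. By the area
formula, the integral in (\ref{eq_visit}) is at most
$$d\cdot\hh^2(E)\cdot\#\{k\in G:\abs k\leq CR\}.$$
It follows that $G$ is a lattice in $A(\cc)$.

Every point of $\Sigma$ can now be moved by $G$ to a point whose projection to
$A(\cc)$ lies in a fixed bounded set. Such points of $\Sigma$ form a bounded
set, because $u(z)=Az+o(\abs z)$. So $\Sigma/G$ is compact, and it defines a
simple closed curve $Y$ in $X$. As $Y$ lifts to $\rr^4/G$, its class is a multiple
of $A(1)\wedge A(i)=[m]$. The multiple is positive, since $\omega$ is positive on
both classes. Thus $[Y]\cdot[Y]=0$, and by adjunction $Y$ is an embedded torus.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_positive}]
By ergodic decomposition we may assume that $m$ is ergodic.

Suppose first that $m$ is diffuse. Let $\mu$ and $\mu'$ be the measures defining
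$T$ and $T_m$. Let $\rho_\e$ be a smooth kernel of integral $1$, supported in
$B(0,\e)$, with $0\leq\rho_\e\leq C\e^{-4}$. The convolution of $T$ with $\rho_\e$ is
a smooth closed form, Poincar\'e dual to $[T]$. Evaluating $T_m$ on it gives
\begin{equation}\label{eq_conv}
[T]\cdot[m]=\iint\rho_\e(x-y)\,\xi\cdot\eta\;d\mu(x,\xi)\,d\mu'(y,\eta).
\end{equation}
On the support of the integrand, $\eta$ is within $C\e$ of a $J_x$-complex line.
So $\xi\cdot\eta\geq-C_1\e^2$ by Lemma \ref{lem_angle}. We claim that
\begin{equation}\label{eq_error}
\e^2\iint\rho_\e(x-y)\,d\mu\,d\mu'\leq
C\int\frac{\norm T(B(y,\e))}{\e^2}\,d\norm{T_m}(y)\longrightarrow0 .
\end{equation}
Indeed, by the Vitali covering lemma, for each $\kappa>0$ the set of points $y$
where $\limsup_{\e\to0}\e^{-2}\norm T(B(y,\e))\geq\kappa$ has finite $\hh^2$
measure. Since $m$ is diffuse, the last integrand tends to zero almost
everywhere. It is bounded by Lemma \ref{lem_lelong}. This proves
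(\ref{eq_error}), hence $[T]\cdot[m]\geq0$.

If $m$ is not diffuse, let $Y$ be a torus given by Lemma \ref{lem_torus}. Its
normal bundle is trivial, so $Y=\pi^{-1}(0)$ for a submersion $\pi$ from a tubular
neighborhood of $Y$ to $\rr^2$, compatible with the orientations. Let $\sigma_\e$
be a nonnegative $2$-form on $\rr^2$ of integral $1$ and size $O(\e^{-2})$,
supported in the annulus $\{\e<\abs w<2\e\}$. The closed form $\pi^*\sigma_\e$ is
Poincar\'e dual to $Y$.

At a point $x$ of its support this form is $\xi\mapsto f(x)\,\xi\cdot\eta(x)$, where
$0\leq f\leq C\e^{-2}$ and $\eta(x)$ is the unit $2$-vector of $\ker d\pi_x$. Again
$\eta(x)$ is within $C\e$ of a $J_x$-complex line. By Lemma \ref{lem_angle},
$$[T]\cdot[Y]=T(\pi^*\sigma_\e)\geq-C\,\norm T(\{\e<\abs\pi<2\e\}),$$
and the right hand side tends to zero with $\e$.
\end{proof}

\subsection{Absence of crossings}
The same computation shows that crossings are detected by the intersection
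number. For laminar currents on complex surfaces, the corresponding comparison
between intersections of leaves and products of currents is found in
\cite[\S8]{bls} and \cite[\S4]{du}.

\begin{prop}\label{prop_cross}
If $m$ and $m'$ are stationary curves with $[m]\cdot[m']=0$, then
$m\otimes m'$-almost every pair $(u,u')$ does not cross.
\end{prop}

\begin{proof}
By Proposition \ref{prop_positive}, almost every pair of ergodic components has
intersection number zero. So we may assume that $m$ and $m'$ are ergodic. We may
also assume that they have positive energy, since a constant map crosses
nothing. If neither is diffuse, $u$ and $u'$ are open maps to two embedded tori
with intersection number zero. These tori are disjoint or equal, and there is no
crossing.

Otherwise we may assume that $m'$ is diffuse. Put $F(z,w)=u(z)-u'(w)\in X$. The
Jacobian of $F$ is $(u_s\wedge u_t)\cdot(u'_s\wedge u'_t)$. For $R>0$, consider
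$$I_\e(u,u')=\int_{D_R\times D_R}\rho_\e(F)
\left(\operatorname{Jac}F+C_1\e^2\abs{u_s\wedge u_t}\abs{u'_s\wedge u'_t}\right).$$
The integrand is nonnegative. By stationarity, (\ref{eq_conv}) and
(\ref{eq_error}), the expectation of $I_\e$ tends to
$\abs{D_R}^2\,[m]\cdot[m']=0$. Fatou's lemma gives $\liminf_{\e\to0}I_\e=0$ almost
surely.

Suppose now that $F$ has an isolated zero in $D_R\times D_R$. For small $\e$, the
integral of $\rho_\e(F)\operatorname{Jac}F$ over a small neighborhood of this zero is
the local degree. So $I_\e\geq1$, which almost surely does not happen. It remains
to let $R\to\infty$.
\end{proof}

\section{The rotation sphere}\label{sec_sphere}

\subsection{Disks with boundary in a hyperplane}
We turn to the lower bound on $\el$.

\begin{prop}\label{prop_large}
For every oriented plane $Q$ there is a nonzero $\alpha\in\el$ with
$Q\cdot\alpha=0$.
\end{prop}

The proof uses disks attached to large Lagrangian submanifolds, which are also
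the source of entire curves in \cite{c1,fy,ng}. In any unitary coordinates
$(z_1,z_2)$ on $\rr^4=\cc^2$, consider the Lagrangian cylinder
$N_r=\{\abs{z_1}=r,\ \operatorname{Im}z_2=0\}$.

\begin{lem}[Gromov]\label{lem_gromov}
For every $r>0$ there is a $J$-holomorphic disk
$u:(\overline\dd,\partial\dd)\to(\rr^4,N_r)$ such that $z_1\circ u$ has winding number
$1$ on $\partial\dd$. It satisfies $\int u^*\omega=\pi r^2$.
\end{lem}

\begin{proof}
This is the standard cobordism argument of \cite{g1}, and we check its
hypotheses. Join $i$ to $J$ by a path of $\Gamma$-periodic structures tamed by
$\omega$. Fix $q\in N_r$, and consider the disks in the given class with $u(1)=q$,
modulo reparametrization.

The class generates $\pi_2(\rr^4,N_r)\simeq\zz$, so its area $\pi r^2$ is the least
positive area of a disk. Hence the disks are simple \cite{la}, and no disk can
bubble off. There are no nonconstant spheres. The structures and $N_r$ have
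uniformly bounded geometry, so the monotonicity inequalities \cite[\S4]{si} keep
the disks in a fixed compact set. All this persists under small compactly
supported perturbations of the path.

For the structure $i$ there is exactly one such disk, a flat one, and it is
regular. By cobordism their number is odd for generic structures close to $J$.
Compactness gives a disk for $J$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_large}]
The $2$-form $\alpha\mapsto Q\cdot\alpha$ is $dh\wedge dk$ for two linear forms $h$ and
$k$. We may scale $h$ and choose unitary coordinates so that
$h=\operatorname{Im}z_2$. Let $u_n$ be the disk of Lemma \ref{lem_gromov} for $r=n$.
Because of the winding number, $z_1\circ u_n$ vanishes somewhere. We reparametrize
so that it vanishes at $0$.

By (\ref{eq_qr}), Proposition \ref{prop_homog} applies to $V_n=(u_n-u_n(0))/n$. Let
$V$ be a limit. On $\partial\dd$ we have $\abs{z_1\circ V_n}=1$, and $h\circ V_n$ is
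constant. The trace operator $W^{1,2}(\dd)\to L^2(\partial\dd)$ is compact, so the
trace of $V$ has the same two properties. On the other hand $V(0)=0$ by local
uniform convergence. Hence $V$ is not constant.

Put $\alpha=\int_\dd V_s\wedge V_t$. It belongs to the closed convex cone $\el$, and
$\omega(\alpha)\geq K^{-1}\int\abs{dV}^2>0$. Finally
$$Q\cdot\alpha=\int_\dd d(h\circ V)\wedge d(k\circ V)=0,$$
because $h\circ V$ differs by a constant from a function in $W^{1,2}_0(\dd)$.
\end{proof}

\subsection{Convexity}
We can now combine the two bounds.

\begin{proof}[Proof of Theorem \ref{theo_sphere}]
Let $\Lambda_J$ be the set of planes $a+b$ which belong to $\el$. By Proposition
\ref{prop_positive},
\begin{equation}\label{eq_LL}
\alpha\cdot\alpha'\geq0\quad\text{for all }\alpha,\alpha'\in\el .
\end{equation}
In view of (\ref{eq_lip}), $\Lambda_J$ is the graph of a $1$-Lipschitz map $\beta_J$
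from a subset of $S^-$ to $S^+_\omega$.

\medskip
\noindent{\bf The map is defined everywhere.} Consider
$$U=\{\theta\in\Lambda^2\rr^4:\ \theta\cdot\alpha>0\text{ for all }
\alpha\in\el\setminus\{0\}\}.$$
This is an open convex cone. It contains the Poincar\'e dual of $\omega$, which
has positive square. Being nonempty, it is dense in the dual cone of $\el$. By
Proposition \ref{prop_large}, $\el\neq\{0\}$ and $U$ contains no vector of square
zero. Since $U$ is connected, $\theta\cdot\theta>0$ on all of $U$.

Fix $a\in S^-$. The compact convex set $B_a=\{a+b:\ b\in\Lambda^+,\ \abs b\leq1\}$
consists of vectors of nonpositive square, so it is disjoint from $U$. Hence
there is $\alpha\neq0$ with $\alpha\cdot\theta\geq0$ on $U$ and $\alpha\cdot\theta\leq0$ on
$B_a$. As $\el$ is a closed convex cone, the first condition implies $\alpha\in\el$.
The second one reads $\abs{\alpha^+}\leq\langle\alpha^-,a\rangle$. Using
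$\alpha\cdot\alpha\geq0$ from (\ref{eq_LL}), we obtain
$$\abs{\alpha^+}\leq\langle\alpha^-,a\rangle\leq\abs{\alpha^-}\leq\abs{\alpha^+}.$$
So equality holds throughout, and $\alpha$ is a positive multiple of $a+b$ for some
$b\in S^+$. Thus $\beta_J$ is defined on all of $S^-$, and i is equivalent to ii.

\medskip
\noindent{\bf The other conditions.} By (\ref{eq_lip}),
$$(a+b)\cdot(a+\beta_J(a))=-\tfrac12\abs{b-\beta_J(a)}^2 .$$
Therefore a plane which has nonnegative intersection with every element of
$\Lambda_J$ belongs to $\Lambda_J$. Under iii this holds by Proposition
\ref{prop_positive}. Under iv it holds because taming forms are positive on the
nonzero currents $T_m$. So each of iii and iv implies i.

Conversely, assume ii. Then iii holds, with the current $T_m$. Let $P^*$ be the
Poincar\'e dual of $P$. By Proposition \ref{prop_positive}, for each $\e>0$ the
class $P^*+\e[\omega]$ is positive on all nonzero closed positive currents. By
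Sullivan's theorem it contains a taming form, which gives iv.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo_curves}]
Area and energy are comparable by (\ref{eq_qr}). So item i follows from
Proposition \ref{prop_homog}, since $V_s\wedge V_t$ has square zero.

Let $u(z)=Az+o(\abs z)$ with $A\neq0$. By (\ref{eq_cacc}) the area of $u$ on $D_r$ is
$O(r^2)$. Item i applied to $u(nz)$ shows that $A$ has rank two and that
$A(\cc)\in\Lambda_J$. Conversely, let $P\in\Lambda_J$ be the class of $m$, and let
$m=\int m_y\,d\nu(y)$ be the ergodic decomposition. Then $P=\int[m_y]\,d\nu(y)$. By
Proposition \ref{prop_ergodic}, each nonzero $[m_y]$ spans the asymptotic plane of
$m_y$-almost every curve. If $P$ is extremal, almost all these classes are
multiples of $P$. This proves ii.

If $u$ and $u'$ have transverse asymptotic planes, the map
$(z,w)\mapsto u(z)-u'(w)$ is properly homotopic to a linear isomorphism of
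$\rr^4$. So it has degree $\pm1$. By \S\ref{subs_local} its zeros are isolated and
have positive local degree, hence there is exactly one. The rest of iii is
Proposition \ref{prop_cross}.
\end{proof}

\section{Varying the almost complex structure}\label{sec_vary}

It remains to see which spheres occur. We show that finitely many rational
rotation planes can be prescribed, subject only to the necessary inequalities.
A plane is {\em rational} if it is spanned by vectors of $\Gamma$.

\begin{prop}\label{prop_prescribe}
Let $P_1,\ldots,P_n$ be distinct rational oriented planes such that
$\omega(P_j)>0$ and $P_j\cdot P_k\geq0$ for all $j,k$. Then there is a smooth $J$ tamed
by $\omega$ such that $\Lambda_J$ contains every $P_j$.
\end{prop}

We need a known fact of linear algebra, whose proof we include.

\begin{lem}\label{lem_linear}
If $\omega(P)>0$, $\omega(Q)>0$ and $P\cdot Q>0$, then $P$ and $Q$ are complex lines for
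some linear complex structure tamed by $\omega$.
\end{lem}

\begin{proof}
Choose bases $(v_1,v_2)$ of $P$ and $(w_1,w_2)$ of $Q$ with
$\omega(v_1,v_2)=\omega(w_1,w_2)=1$. Let $M$ be the matrix $(\omega(v_k,w_l))$. In the
resulting basis of $\rr^4$ the Pfaffian of $\omega$ is $1-\det M$. It is positive
because $P\cdot Q>0$. Acting by $SL_2(\rr)\times SL_2(\rr)$, we may assume that
\begin{itemize}
\item[-] $M=\tau I$ with $0<\tau<1$, if $\det M>0$;
\item[-] $M=\operatorname{diag}(\tau,-\tau)$, if $\det M<0$;
\item[-] $\norm M<1$, if $\det M=0$.
\end{itemize}
Let $J$ act on both planes by the standard rotation matrix $j$. For
$v=(x,y)\in P\oplus Q$,
$$\omega(v,Jv)=\abs x^2+\abs y^2+x^{T}(Mj+jM)y .$$
In each of the three cases $\norm{Mj+jM}<2$, so $J$ is tame.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_prescribe}]
Choose linear tori $Y_j\subset X$ parallel to the $P_j$, in general position. If
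$j\neq k$ and $P_j\cdot P_k=0$, the two planes lie in a hyperplane, so $Y_j$ and $Y_k$
are disjoint. Otherwise they meet transversally in finitely many points. There
are no triple points.

Near each double point let $J$ be the constant structure given by Lemma
\ref{lem_linear}. Next consider the space of tame linear structures which
preserve $P_j$. In the decomposition of $\rr^4$ into $P_j$ and its symplectic
orthogonal they are block triangular. Scaling the off-diagonal block to zero
retracts this space onto a product of two half-planes, so it is contractible.
Hence $J$ extends along each $Y_j$ so as to preserve $P_j$. It then extends to $X$,
since the space of all tame linear structures is contractible. The tori $Y_j$ are
$J$-holomorphic, and $P_j\in\Lambda_J$ by Theorem \ref{theo_sphere}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo_dense}]
We treat the three assertions in turn.

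\medskip
\noindent{\bf Continuity.} Let $J_n\to J$ uniformly, and suppose that
$P_n\in\Lambda_{J_n}$ converges to $P$. Choose closed $J_n$-positive currents of
class $P_n$. Their masses are bounded, since $\omega$ tames the $J_n$ uniformly. Any
limit is a closed $J$-positive current of class $P$. So $P\in\Lambda_J$ by Theorem
\ref{theo_sphere}. As $S^-\times S^+$ is compact and $\beta_J$ is continuous, it
follows that $\beta_{J_n}\to\beta_J$ uniformly.

\medskip
\noindent{\bf Density.} Let $\beta:S^-\to S^+_\omega$ be $1$-Lipschitz, and let $\e>0$.
For $\tau<1$, the self-map of the hemisphere which multiplies the spherical
distance to the pole by $\tau$ strictly decreases distances. Composing $\beta$ with
it, for $\tau$ close to $1$, we may assume that $\beta$ strictly decreases distances.

Choose a finite $\e$-dense set of points $a_j\in S^-$. By (\ref{eq_lip}) the planes
$a_j+\beta(a_j)$ have pairwise strictly positive intersections, and $\omega$ is
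positive on them. These conditions are open and rational planes are dense. So we
can move each plane by less than $\e$ and apply Proposition \ref{prop_prescribe}.
Since $\beta_J$ and $\beta$ are both $1$-Lipschitz, the resulting $J$ satisfies
$\abs{\beta_J-\beta}\leq4\e$.

\medskip
\noindent{\bf The example.} Write $e_{jk}=e_j\wedge e_k$, and define orthonormal bases
$(a_j)$ of $\Lambda^-$ and $(b_j)$ of $\Lambda^+$ by
$$b_1,a_1=\frac{e_{12}\pm e_{34}}{\sqrt2},\qquad
b_2,a_2=\frac{e_{13}\pm e_{42}}{\sqrt2},\qquad
b_3,a_3=\frac{e_{14}\pm e_{23}}{\sqrt2}.$$
Take $\Gamma=\zz^4$, and take for $\omega$ the self-dual form dual to $b_1+b_2+b_3$. Up
to a rotation and a scalar, this agrees with our normalization.

The six planes $\pm a_j+b_j$ are the coordinate planes, suitably oriented, and they
satisfy the hypotheses of Proposition \ref{prop_prescribe}. Let $J$ be the
resulting structure. For $a=\sum t_ja_j\in S^-$, the plane
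$$a+\sum_j\abs{t_j}\,b_j=\sum_j\abs{t_j}\left(\operatorname{sign}(t_j)\,a_j+b_j\right)$$
belongs to the convex cone $\el$. Therefore $\beta_J(a)=\sum_j\abs{t_j}\,b_j$.
\end{proof}

\end{document}
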